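\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\Area}{\mathrm{Area}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Delaunay-type hypertori in spheres and complex projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that, for every $n\geq2$, the $n$-torus embeds in the round sphere $S^{n+1}$ with any sufficiently large constant mean curvature. The same holds for tori of codimension one in complex projective spaces. A torus action accounts for about half of the circle factors. The others are obtained by bending a Euclidean cylinder, which is kept in equilibrium by finite chains of small spheres that do not change its topology.
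\end{abstract}
\maketitle

\section{Introduction}
Every closed orientable surface embeds minimally in the round $3$-sphere, by a theorem of Lawson \cite{lawson}. In higher dimensions, little is known about which closed manifolds embed in $S^{n+1}$ as minimal hypersurfaces, or even with constant mean curvature (CMC). Throughout, the \emph{mean curvature} is the sum of the principal curvatures.

The basic test case is the \emph{hypertorus} $T^n=S^1\times\dots\times S^1$. In $S^3$ one has the Clifford tori and the Delaunay tori that bifurcate from them. Bettiol and Piccione \cite{bp} extended this picture to a large class of cohomogeneity one manifolds, including spheres and projective spaces. Their Delaunay-type hypersurfaces are diffeomorphic to principal orbits, so in $S^{n+1}$ they are tori only if $n=2$.

In 1980, Hsiang and Hsiang \cite{hh} announced a minimal embedding of $T^4$ in $S^5$, and pointed out that the existence of embedded minimal hypertori was open in all other dimensions $n\geq3$. Carlotto and Schulz \cite{cs} confirmed that example and settled the case $n=3$, answering a question of Choe and Fraser \cite{cf}. Embedded $3$-tori with nonzero CMC were then found by Huang and Wei \cite{hw} and by Lai and Wei \cite{lw}. These constructions solve an ODE, and in higher dimensions they yield products such as $S^p\times S^p\times S^1$; see \cite{ft,lw2} for recent results of this kind. To our knowledge, no embedded CMC hypertorus in $S^{n+1}$ has appeared in the literature for any $n\geq5$.

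The difficulty is that a torus of isometries of $S^{n+1}$ has dimension at most $\frac n2+1$, so about half of the circle factors cannot come from symmetries. The CMC tubes of Mahmoudi, Mazzeo and Pacard \cite{mmp} only trade the problem for that of finding minimal tori of codimension two. Our main result covers all dimensions.

\begin{mainthm}
For every $n\geq2$ there exists $\HH_n>0$ such that, for all $\HH\geq\HH_n$, the round sphere $S^{n+1}$ contains an embedded hypersurface diffeomorphic to $T^n$ with constant mean curvature $\HH$. Likewise, for every $l\geq2$ and all $\HH\geq\HH_{2l}$, the complex projective space $\C P^l$ contains an embedded hypersurface diffeomorphic to $T^{2l-1}$ with constant mean curvature $\HH$.
\end{mainthm}

In particular, round spheres of all dimensions contain closed embedded CMC hypersurfaces that are aspherical. Our method requires $\HH$ to be large, and does not decide the minimal case of the question in \cite{hh}.

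Let us describe the construction. We work in the orbit space of a maximal torus $\T^k$ of isometries, whose dimension is $d=n+1-k$. At the scale $1/\HH$ this space is nearly Euclidean. By Alexandrov's theorem, $\R^d$ contains no embedded CMC hypertorus, but we show that it contains \emph{punctured} ones, with finitely many Delaunay ends. These are obtained by attaching a periodic array of ends to the cylinder $S^1\times\R^{d-2}$, and bending its flat directions into circles one at a time. The fluxes of the ends serve as control parameters, and they remove all resonances of the cylinder, which are the source of the bifurcations in \cite{bp} and of the gaps in \cite{mmp}.

We then place such a hypersurface near the orbit of largest volume. The gradient of the orbit volume exerts a small force on each bulge of an end. The flux can therefore decrease along the end until it vanishes, at which point the end closes up with a last sphere. Since the number of spheres is an integer, the fluxes cannot be chosen exactly, and the punctured hypertorus must admit all nearby balanced fluxes. This is arranged by adding further ends, through a convexity argument. For $n\geq5$, the resulting hypertori condense, as $\HH\to+\infty$, on a set homeomorphic to the product of $\T^k$ and a finite tree.

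Several tools come from earlier work. Gluing spheres along balanced graphs, and bending periodic pieces, go back to Kapouleas \cite{kap,kap2}; see Breiner and Kapouleas \cite{bk} for higher dimensions. Our analysis of necks follows the Cauchy data method of Mazzeo and Pacard \cite{mp} and Fakhi and Pacard \cite{fp}. We use the flux of Korevaar, Kusner and Solomon \cite{kks}, the pairing of Jacobi fields of Kusner, Mazzeo and Pollack \cite{kmp}, and the addition of thin ends of Mazzeo, Pacard and Pollack \cite{mpp}. That an ambient force can terminate a chain of spheres was discovered by Butscher and Mazzeo \cite{bm}, and extended to networks by Butscher \cite{butscher}. In their setting, the force is the gradient of the scalar curvature.

Section~\ref{sec:orbit} contains the reduction to the orbit space, and Section~\ref{sec:necks} contains the gluing analysis. Punctured hypertori are constructed in Section~\ref{sec:models}, and the curves followed by their ends in Section~\ref{sec:strings}. The Theorem is proved in Section~\ref{sec:main}.

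\section{Orbit space and fluxes}\label{sec:orbit}

\subsection{Reduction}\label{subsec:reduction}
Let $k=\lfloor n/2\rfloor+1$. Regard $S^{n+1}$ as the unit sphere of $\C^k$ if $n$ is even, and of $\C^k\times\R$ if $n$ is odd. Set
\[
d=n+1-k,\qquad m=d-1.
\]
The principal part of $S^{n+1}/\T^k$ is the subset $B$ of the round sphere $S^d$ where the first $k$ coordinates $r_1,\dots,r_k$ are positive. For odd $n$ there is one more coordinate, denoted $\zeta$. The principal orbits form a trivial bundle over $B$, and their volume is proportional to $w=r_1\cdots r_k$. Let $o\in B$ be the maximum point of $w$.

The preimage of a hypersurface $\Sigma\subset B$ with unit normal $\nu$ is diffeomorphic to $\Sigma\times\T^k$, and its mean curvature is $H_\Sigma+\partial_\nu\log w$, see \cite{hl}. Use stereographic coordinates $X$ centered at $o$, in which the metric is $\phi^2|\dd X|^2$ with $\phi(0)=1$. Let $\rho=m/\HH$ and $X=\rho x$. The preimage has constant mean curvature $\HH$ if and only if the Euclidean mean curvature in the variable $x$ satisfies
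\begin{equation}\label{eq:main}
H=h(\rho x)-\rho\,\langle Y(\rho x),\nu\rangle,\qquad h=m\phi,\quad Y=\nabla\log(w\phi^m).
\end{equation}
Thus, we need an embedded $m$-torus in $\R^d$ that solves \eqref{eq:main}, on which $\rho x$ is small.

For $n=2$, the Clifford tori prove the Theorem. For $n=3,4$, we have $m=1$, and the unit circle solves \eqref{eq:main} with $\rho=0$. The equation is invariant under a dihedral group, of order $4$ or $6$, that fixes no nonzero Jacobi field of the circle. These cases therefore follow from the Implicit Function Theorem. \emph{From now on, $n\geq5$, so that $m\geq2$ and $k\geq3$.}

\subsection{Fluxes}
Fix a constant $h$. Let $\Gamma$ be a cross section of a hypersurface $\Sigma\subset\R^d$, with unit conormal $\vec c$. Let $D$ be a disk spanning $\Gamma$ across the enclosed region, with unit normal $\vec n$ pointing to the same side as $\vec c$. The \emph{flux} through $\Gamma$ is
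\[
F=\int_\Gamma\vec c-h\int_D\vec n.
\]
By the Divergence Theorem, the outward fluxes of a compact domain $\Sigma'\subset\Sigma$ satisfy
\begin{equation}\label{eq:flux}
\sum F=-\int_{\Sigma'}(H-h)\,\nu.
\end{equation}
If $\Sigma$ varies through hypersurfaces with $H=h$, with normal speed $\varphi$, then
\begin{equation}\label{eq:dflux}
\langle\dot F,A\rangle=\int_\Gamma\langle A,\nu\rangle\,\partial_{\vec c}\,\varphi-\varphi\,\partial_{\vec c}\langle A,\nu\rangle\qquad\text{for all }A\in\R^d.
\end{equation}
Finally, consider one period of a Delaunay unduloid with $H=h$, flux $F$ and period vector $b$. The first variation formula for linear vector fields gives
\begin{equation}\label{eq:virial}
\int\nu\otimes\nu=(\Area-h\Vol)\,I-b\otimes F.
\end{equation}

\section{Necks and trees of spheres}\label{sec:necks}

\subsection{Necks}
A \emph{bead} is a unit sphere in $\R^d$. A \emph{core} is a hypersurface with marked points, near each of which it is close to a cylinder $S^1(1/m)\times\R^{m-1}$. A \emph{contact} consists of a bead or core $P_-$ and a bead $P_+$ that are externally tangent at a point, called the \emph{site}. The outer normal $e_0$ of $P_-$ at the site is the \emph{reference direction}. Let $D_\pm\subset P_\pm$ be the disks of radius $r_0$ around the site.

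We will replace these disks by a neck that solves $H=f(x,\nu)$, allowing $P_+$ to translate. Here $f$ is close to $m$ and depends smoothly on finitely many parameters. Among these we include the constant $h$, close to $m$, used to define fluxes. Closeness of $f$ and of the core is measured in $C^N$ for a large fixed $N$.

The neck depends on boundary values $\psi_\pm\in C^{2,\alpha}(\partial D_\pm)$, on the norm $t$ of its flux, and on a parameter $q$. If $P_-$ is a bead, $q$ is a unit vector near $e_0$, and prescribes the direction of the flux. If $P_-$ is a core, $q$ is a point of the tangent plane near the site, and prescribes the position of the neck. Fluxes are oriented from $P_-$ to $P_+$.

\begin{lemma}\label{lem:neck}
There exist $r_0,\eta,\delta>0$, depending only on $m$, with the following property. Suppose that $0<t\leq\eta$, that $\|\psi_\pm\|\leq\eta$, and that $q$, $f$, $P_-$ are within $\eta$ of their standard values. Then there exist a position $b$ of the center of $P_+$ and an embedded hypersurface diffeomorphic to $S^{m-1}\times[0,1]$, with $H=f$, bounded by the normal graphs of $\psi_\pm$. Its flux through the waist satisfies $|F|=t$, and $F=tq$ if $P_-$ is a bead. Over the outer halves of $D_\pm$, it is the normal graph of functions $u_\pm\in C^{2,\alpha}$. Moreover:
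\begin{itemize}
\item[(i)] $Z=(u_-,u_+,b,F/t)$ is smooth in $(\log t,q,\psi_\pm,f)$, with uniformly bounded derivatives, and $Z=Z^0+O(t^\delta)$. The limit $Z^0$ describes two disks with $H=f$ and boundary values $\psi_\pm$. They are tangent at a point $p^0$, which has normal $q$ or lies over $q$, respectively, and $F/t$ tends to the normal at $p^0$.
\item[(ii)] If $f\equiv h=m$, then $u_-=u_-^0+tG+O(t^{1+\delta})$. The normal speed of the variation $G$ is the Dirichlet Green's function of the Jacobi operator of the lower disk, with pole $p^0$.
\end{itemize}
The error terms may be differentiated three times in the variables listed in {\rm(i)}. The construction commutes with rigid motions and depends continuously on $P_-$.
\end{lemma}

\begin{proof}
Dilate by $1/r_0$, take the site as origin and $e_0$ as vertical direction, and let $r$ be the distance to the vertical axis. For small $r_0$, the rescaled $f$ is small, and the normal exponential charts of $P_\pm$ are close to the identity.

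Given $c$ near $0$ and a unit vector $e$ near $e_0$, consider the rigid motion that rotates $e_0$ to $e$ in their common plane, and then translates by $c$. Using a cutoff, define charts $\Theta_\pm$ that equal this motion for $r\leq\frac18$, and equal the normal exponential chart of $P_\pm$ for $r\geq\frac14$, where $P_+$ is centered at $b$. Let $C_\lambda$ be the part $r\leq1$ of the vertical catenoid with waist radius $\lambda$. Deform it by a function $v$, along a scale invariant and rotationally symmetric field that is normal near the waist and vertical for $r\geq K\lambda$, with $K$ large. Then map the two halves by $\Theta_\pm$.

\smallskip\noindent\emph{The linear problem.}
Fix $\varepsilon=1/(10m)$, and use scale invariant H\"older norms with weights $r^{1+\varepsilon}$ for $v$ and $r^{\varepsilon-1}$ for the mean curvature. Call spherical harmonics on $S^{m-1}$ \emph{low} if their degree is $0$ or $1$, and \emph{high} otherwise. We require that the low modes of $v$ have zero Cauchy data on the waist, and we prescribe the high modes of $v$ on the boundary.

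With these conditions, the Jacobi operator of $C_\lambda$ has an inverse bounded independently of $\lambda$. For low modes, this follows by integrating from the waist, as their indicial roots are at most $1$. For high modes, failure of the estimate would give, after rescaling, a nonzero Jacobi field bounded by $r^{1+\varepsilon}$ and having only high modes. It would be defined on $\R^m\setminus\{0\}$, or on the punctured unit disk with zero boundary values, or on the complete catenoid. High indicial roots are at least $2$ or at most $-m$, which excludes the first two cases. In the third, the field is $O(r^{-m})$. Each of its modes then vanishes, by comparison with the positive solution of degree $1$ given by horizontal translations, which decays like $r^{1-m}$.

\smallskip\noindent\emph{The nonlinear problem.}
The weighted norm controls $|v|/r$. Hence the equation $H=f$ is smooth in $v$ and in all parameters, including $\log\lambda$, with uniform bounds. (Identify the $C_\lambda$ for $\lambda$ in a dyadic interval.) It has a unique small solution $v$, with uniformly bounded derivatives in the parameters.

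For $\lambda=0$, the same argument gives solutions $v^0$ on two disks. Their singularities are removable, and they vanish to second order at the origin. Cutting off $v^0$ where $r$ is comparable to $\lambda$ gives an approximate solution on $C_\lambda$, with pointwise error $O(\lambda/r+\lambda|\log\lambda|)$. The weighted norm of this error is $O(\lambda^{1-\varepsilon})$, so
\begin{equation}\label{eq:vv0}
v=v^0+O(\lambda^{1-\varepsilon}r^{1+\varepsilon}).
\end{equation}
The flux through the waist is $|S^{m-1}|\lambda^{m-1}\big(e+O(\lambda^\varepsilon)\big)$. By interpolation with the uniform bounds on higher derivatives, all errors of the form $O(\lambda^a)$ remain valid for three derivatives in the parameters, with an arbitrarily small loss in $a$.

It remains to choose $(\log\lambda,c,e,b)$ to match $\log t$, $q$ and the low modes of $\psi_\pm$. For a core, the condition on $q$ is that it equals the horizontal part of $c$. This is a square system, and it suffices to check that its limit as $\lambda\to0$ is nondegenerate at the standard data. A variation in the kernel fixes $\log\lambda$. It also fixes the boundary values, and hence each disk relative to its $P_\pm$. Since $q$ is fixed, so is the tangent element $(c,e)$ of the lower disk. Strict convexity of the upper disk then fixes $b$. This proves (i).

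The two limit disks separate quadratically, so \eqref{eq:vv0} shows that the two sheets are disjoint where $r/\lambda$ is large. Elsewhere, the neck is a small perturbation of the catenoid. Thus it is embedded.

\smallskip\noindent\emph{Proof of {\rm(ii)}.}
In the chart $\Theta_-$, let $U$ be the height of the lower sheet on $r\geq K\lambda$, and let $U^0$ be the solution on the whole disk with the same boundary values. By \eqref{eq:vv0}, $W=U-U^0=O(\lambda^{1-\varepsilon})$. The function $W$ vanishes at $r=1$, and solves a linear equation whose coefficients are close to those of the Laplacian. If $m\geq3$, then $r^{-(m-2)(1-\varepsilon)}$ is a supersolution. Therefore, for all $m\geq2$,
\[
|W|+r|\nabla W|\leq C\lambda^{(m-1)(1-\varepsilon)}r^{2-m}.
\]
The equation for $U$ is variational. Let $g$ be the Green's function of its linearization at $U^0$, with pole $x$ in $r\geq\frac14$. Multiply the difference of the equations for $U$ and $U^0$ by $g$, and integrate by parts over $r\geq\sqrt\lambda$. On the inner boundary, replace $g$ by $g(0)$. This yields $g(0)$ times the difference of the vertical fluxes, which is $t(1+O(\lambda^\varepsilon))$ because the disk has no flux. The remaining boundary terms and the quadratic terms are, respectively,
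\[
O\big(\lambda^{(m-1)(1-\varepsilon)+1/2}\big)\quad\text{and}\quad O\big(\lambda^{2(m-1)(1-\varepsilon)+1-m/2}|\log\lambda|\big).
\]
Both are $O(t^{1+\delta})$. The origin of the chart is within $O(t^\delta)$ of $p^0$, so (ii) follows from Schauder estimates and interpolation.
\end{proof}

\subsection{Trees}
Consider a rooted tree of beads, finite or infinite, whose root is in contact with a core or with another bead. Assume that the sites on each bead are at least $65^\circ$ apart. Prescribe $(t,q)$ at every contact, and the boundary value $\psi=\psi_-$ at the first one. For each bead $v$, prescribe a function $f_v$, to be used on $v$ and on the necks to its children, with $x$ measured from the center of $v$.

Let $S_v$ be the bead with its disks removed. The unknowns are a function $u_v\in C^{2,\alpha}(S_v)$ and a vector $a_v\in\R^d$, for each $v$. We require that:
\begin{itemize}
\item the normal graph of $u_v$ satisfies $H=f_v+\langle a_v,\nu\rangle$;
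\item on $\partial S_v$, the normal derivative of $u_v$ agrees with that of the necks determined by the boundary values;
\item the extension of $u_v$ to the whole bead by disks with $H=m$ is $L^2$-orthogonal to the linear functions.
\end{itemize}
Denote by $F_v$ the flux of the neck that joins $v$ to its parent, and by $b_v$ the position of $v$ relative to its parent.

\begin{lemma}\label{lem:tree}
There exists $\eta_1=\eta_1(m)>0$ such that, if all $t\leq\eta_1$ and all other data are within $\eta_1$ of their standard values, this system has a unique small solution. It is smooth in the data $(\log t,q,\psi,f_v)$, with bounds in the supremum norm that do not depend on the tree. Changing the data or the tree at distance at least $i$ from $v$ changes the solution at $v$, and its first derivatives in the data, by $O(2^{-i})$.
\end{lemma}

\begin{proof}
If all $t=0$ and $f_v=m$, the beads decouple, and $u_v=0$, $a_v=0$ is a solution. The linearization on each bead is equivalent to a transmission problem for the Jacobi operator of $S^m$, so it has index zero. An element of its kernel satisfies $-(\Delta+m)u=\langle a,\nu\rangle\mathbf 1_{S_v}$ on $S^m$. Pairing with $\langle a,\nu\rangle$ gives $a=0$, and then $u=0$ by orthogonality. The inverses are uniformly bounded, since the admissible arrangements of sites form a compact set.

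By Lemma~\ref{lem:neck}, the full system is a uniformly $C^1$-small perturbation that couples only adjacent beads. The contraction principle gives all the claims.
\end{proof}

If all $f_v$ equal the constant $h$, the pieces fit together, and \eqref{eq:flux} shows that $a_v=0$ if and only if $F_v$ is the sum of the fluxes of the children of $v$. When this holds for all $v$, the resulting hypersurface is $C^1$, and hence smooth. For small $\eta_1$, the bound of $65^\circ$ ensures that each bead, together with its neighbors and their necks, is embedded.

The lemma also applies to a doubly infinite chain with constant data and $f_v=h$. By uniqueness, the solution is periodic. It is embedded, so it is an unduloid by Alexandrov reflection. For $h=m$ and $|F|=T$, let $\ell(T)$ be its period, and let $E(T)$ be $\Area-m\Vol$ of one period. These functions are analytic for small $T>0$, and $E'=T\ell'$ by the first variation formula. By Lemmas~\ref{lem:neck} and~\ref{lem:tree}, as $T\to0$,
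\begin{equation}\label{eq:ellE}
\ell\to2,\qquad E\to E(0)>0,\qquad T\ell',\ T^2\ell'',\ TE',\ T^2E''\to0.
\end{equation}

An \emph{end} of a tree is a terminal infinite chain with constant data. It converges exponentially to an unduloid, and it stays within distance $2$ of a ray in the direction of its flux.

\section{Punctured hypertori in Euclidean space}\label{sec:models}

In this section $f\equiv h=m$. Consider a core $C$, and a lattice $\Lambda$ of translations, possibly trivial, that preserves $C$ and has compact quotient. Attach trees at finitely many $\Lambda$-orbits of sites. Each tree has finitely many branching beads, and each of its branches terminates in an end.

The unknowns are a function $u$ on $C$ minus its disks, the parameters $(t_s,q_s)$ at each site $s$, and the fluxes $F_1,\dots,F_N$ of the ends, counted modulo $\Lambda$. The flux between two beads is defined to be the sum of the fluxes of the ends beyond them. After solving on the trees by Lemma~\ref{lem:tree}, the following equations remain:
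\begin{itemize}
\item[(a)] the normal graph of $u$ has $H=m$;
\item[(b)] the normal derivative of $u$ agrees with that of the neck at each site;
\item[(c)] the flux of the neck at each site is the sum of the end fluxes of its tree.
\end{itemize}

\begin{definition}
A \emph{model} is a $\Lambda$-invariant solution of (a)--(c) whose associated CMC hypersurface is embedded. It is \emph{regular} if, for every unitary character $\chi$ of $\Lambda$, the complexified linearization of (a)--(c) is surjective on $\chi$-equivariant data.
\end{definition}

These linearizations are Fredholm of index $dN$. Regularity is an open condition, because the characters form a compact set.

\subsection{A periodic model}
Write $\R^d=\R^{a-1}\times\R\times\R^j$, with coordinates $(x,z,y)$, and let $\Lambda=R\,\Z^j$ act on $y$. We normalize the direction of an end as $(\xi,\pm1,\beta)$, and consider the following conditions:
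\begin{itemize}
\item[(D1)] $|\xi|<2a$, and the entries of $\beta$ have absolute value in $\left]\frac12,2\right[$;
\item[(D2)] ends with the same sign that are not $\Lambda$-translates have different $\xi$;
\item[(D3)] if $a=2$, then $\xi<\xi'$ implies $\xi^2+\beta_1^2<\xi'^2+\beta_1'^2$ for such ends.
\end{itemize}

\begin{proposition}\label{prop:periodic}
Let $a=2$, $j=m-1$ and $C=S^1(1/m)\times\R^{m-1}$. There are arbitrarily large $R$ for which there exist regular models with core $C$ satisfying {\rm(D1)--(D3)}, with arbitrarily small fluxes.
\end{proposition}

\begin{proof}
Choose $R$ so that $(2\pi/R)\Z^{m-1}$ has no vector of length $m$. A $\chi$-equivariant Jacobi field of $C$ is a combination of the two components of $\nu$ and of functions $e^{i\langle\omega,y\rangle}$, where $|\omega|=m$ and $\omega$ lies in a coset of this lattice. There are $O(R^{m-2})$ such frequencies. Thus the nonzero equivariant Jacobi fields, for all $\chi$ together, lie in countably many connected real analytic families of nonzero analytic functions, of dimension at most $M=O(R^{m-2})$.

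Fix a large constant $S=S(m)$. For large $R$, there is room for $M+4$ small open subsets of $C$ such that they and their $\Lambda$-translates are at mutual distance at least $S$. Choose them where $\nu$ is very close to $\pm\partial_x$, and so that the normals on four of them always surround the origin of $\R^2$.

Select one site in each set, successively. For a generic choice, none of the current families vanishes identically at the new site. The functions that vanish there lie in countably many analytic families of smaller dimension. In the end, \emph{no nonzero equivariant Jacobi field vanishes at all sites}. Moreover, $\sum t_s^0\nu_s=0$ for some numbers $t_s^0>0$.

At each site attach one bead carrying two ends, with reference directions along
\[
e_s^\pm=\big(\alpha_s^\pm,\ \pm(1-\alpha_s^\pm),\ \pm(1,\dots,1)\big),\qquad\text{where}\quad e_s^++e_s^-=c_s\nu_s.
\]
The last equation determines $\alpha_s^\pm$. Choose $c_s>0$ small, so that the $\alpha_s^+$ are distinct and the $\alpha_s^-$ are distinct. For these directions, $\xi$ is small and $\beta=\pm(1+\xi)(1,\dots,1)$, so (D1)--(D3) hold.

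Fix each $q_s$ at the site, and write the end fluxes as $t_sG_s^\pm$, with $G_s^+=e_s^+/c_s$. By Lemma~\ref{lem:neck}(i), equation (c) divided by $t_s$ determines $G_s^-$ near $e_s^-/c_s$. By Lemma~\ref{lem:neck}(ii), equations (a) and (b) are then $C^1$ in $(u,t)$ up to $t=0$. Extend them to negative $t_s$ by dropping the remainder. Their linearization at $(0,0)$ is equivalent to
\[
(u,t)\longmapsto(\Delta+m^2)u+\sum t_s\delta_s.
\]
By the choice of sites, this is surjective for every $\chi$. The only $\Lambda$-invariant Jacobi fields are the components of $\nu$, so the kernel contains a vector $(u^0,t^0)$. The Implicit Function Theorem gives a curve of solutions tangent to it. Its points near the origin, on one side, have all $t_s>0$ and surjective linearizations.

It remains to check embeddedness. The ends move away from $C$, because their projections to $\R^2$ are almost orthogonal to $\nu_s$. Suppose that two ends of the same sign meet at height $z$. Their $x$-coordinates show that $|\xi-\xi'||z|\leq C(m)$. Since $|\beta-\beta'|\leq C(m)|\xi-\xi'|$, their sites are within $C(m)$ of each other. The latter also holds for ends of opposite signs, which can meet only at bounded height. For large $S$, both ends must therefore belong to the same bead. But the two ends of a bead point in almost opposite directions.
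\end{proof}

\subsection{Bending}

\begin{proposition}\label{prop:bend}
There exist regular models with core diffeomorphic to $T^m$, with $\Lambda=\{0\}$ and with arbitrarily small fluxes, whose ends have pairwise distinct directions.
\end{proposition}

\begin{proof}
Start from Proposition~\ref{prop:periodic}, with $R$ large. We show how to replace $(a,j)$ by $(a+1,j-1)$ while preserving regularity and (D1)--(D3). If $a\geq3$, first rotate $\R^{a-1}$ so that distinct values of $\xi$ remain distinct when $\xi_1$ is deleted.

For small $\kappa$, bend the core by the map
\[
x_1+iy_1\longmapsto(\kappa^{-1}+x_1)e^{i\kappa y_1}-\kappa^{-1},
\]
which fixes the other coordinates. The translation by $R$ in $y_1$ becomes a rotation by the angle $\kappa R$. Move the trees rigidly with their sites, equivariantly under this rotation and the remaining translations. Pulled back to the original core, equations (a)--(c) depend continuously on $\kappa$ in the $C^1$ topology. By regularity, they have solutions that converge to the given model as $\kappa\to0$, with linearizations that are surjective for every character.

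Take $\kappa=2\pi/(MR)$, where $M$ is a large integer. Then the direction $y_1$ closes up into a circle. Decomposing under the rotation group $\Z_M$ shows that the linearization is surjective for every character of the remaining lattice.

For any fixed $z_0$, the part $|z|\leq z_0$ is embedded when $M$ is large, and it contains the core if $z_0$ is large. Let $L=1/\kappa$. At height $\pm z$, the distance from an end to the axis of rotation is, up to an error bounded independently of $M$,
\[
\varrho(z)=\big(L^2+2L\xi_1z+(\xi_1^2+\beta_1^2)z^2\big)^{1/2}.
\]
Consider two ends of the same sign in different orbits. If $a=2$, then (D3) gives $|\varrho(z)-\varrho'(z)|\geq cz$. If $a\geq3$, their coordinates $x_2,\dots,x_{a-1}$ separate linearly in $z$. In both cases, they are disjoint beyond a height $z_0$ that does not depend on $M$.

Now suppose that an end meets its image under a nontrivial element of the symmetry group. Since this element preserves $z$, it moves some point of the end by at most $C(m)$. However, (D1) gives $\varrho\geq c(m)L$, so every point of the end is moved by at least $c(m)R$. For large $R$ this is a contradiction.

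The new vectors $\xi$ are close to the vectors $(\xi,\beta_1)$ and their images under $\Z_M$. They satisfy (D1). They satisfy (D2) because $\beta_1\neq0$, and because different orbits are distinguished by $\xi_1^2+\beta_1^2$ or by $(\xi_2,\dots,\xi_{a-1})$. After $m-1$ steps, the core is an $m$-torus.
\end{proof}

\subsection{Prescribing the fluxes}
From now on, all models are as in Proposition~\ref{prop:bend}. The solutions of (a)--(c) near such a model form a manifold $\M$ of dimension $dN$. By \eqref{eq:flux}, the map
\[
\Phi=(F_1,\dots,F_N)\colon\M\longrightarrow(\R^d)^N
\]
takes values in the subspace $\sum F_i=0$. Thus its \emph{nullity}, $\dim\ker\dd\Phi$, is at least $d$. We call the model \emph{rigid} if the nullity equals $d$, that is, if $\Phi$ is a submersion onto this subspace.

We shall need to \emph{add an end} to a model. Choose an existing end, and a generic unit vector $e$ at an angle between $80^\circ$ and $100^\circ$ with it. At a bead far out on this end, attach a new end with flux $te$. Since $d\geq3$, the corresponding ray stays far from all other ends, and the same is true for nearby $e$.

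By Lemma~\ref{lem:neck}(ii), equations (a)--(c) and their linearizations are $C^1$ in $t\geq0$. Hence, for small $t>0$, we get a manifold of regular models, which we identify with $\M$ by the Implicit Function Theorem. Let $\Phi_t\colon\M\to(\R^d)^N$ be the fluxes of the old ends. The nullity of the new model is $\dim\ker\dd\Phi_t$. In particular, adding an end does not increase the nullity.

\begin{proposition}\label{prop:rigid}
There exist rigid models with arbitrarily small fluxes.
\end{proposition}

\begin{proof}
Among models whose fluxes are less than a given bound, take one of least nullity. Then $\Phi$ has constant rank near it, and adding an end does not increase this rank.

Let $U\in\ker\dd\Phi$, and let $\varphi_U$ be the corresponding Jacobi field on the whole hypersurface. The map $U\mapsto\varphi_U$ is injective. Indeed, if $\varphi_U=0$, then $u$ does not vary. By the orthogonality condition, neither do the functions $u_v$ and the centers of the beads. Equation (c) fixes $t_s$, and $q_s$ is determined by the center of the adjacent bead. By Lemma~\ref{lem:tree}, on the $i$th end $\varphi_U$ differs from a translation field $\langle A_i(U),\nu\rangle$ by an exponentially decaying term. Write $A=(A_1,\dots,A_N)$.

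Apply Green's formula to $\varphi_U$ and the normal speed of any variation in $\M$, which grows at most linearly. By \eqref{eq:dflux}, $A(U)$ is orthogonal to the image of $\dd\Phi$. Next, apply it to $\varphi_U$ and the variation given by adding an end in direction $e$. Let $x_e$ be the point of the chosen bead with normal $e$. By Lemma~\ref{lem:neck}(ii),
\begin{equation}\label{eq:green}
\big\langle\partial_t\Phi_t|_{t=0},A(U)\big\rangle=-\varphi_U(x_e).
\end{equation}
This holds for an open set of $e$, so $A$ is injective by unique continuation. Comparing dimensions, $A$ maps $\ker\dd\Phi$ isomorphically onto $(\operatorname{im}\dd\Phi)^\perp$. These statements hold at all nearby points of $\M$.

By the Constant Rank Theorem, $\operatorname{im}\dd\Phi$ is constant along a fiber of $\Phi$. Thus any $U\in\ker\dd\Phi$ extends to a vector field on the fiber for which $A(U)$ is constant. Follow its integral curve, with parameter $\sigma$, and let $g(\sigma,e)=\langle x_e,e\rangle$ be the support function of the chosen bead. Then $\partial_\sigma g=\varphi_U(x_e)$. Since the rank of $\dd\Phi_t$ does not increase with $t$, the derivative $\partial_t\dd\Phi_t|_{t=0}$ maps $\ker\dd\Phi$ into $\operatorname{im}\dd\Phi$. Differentiating \eqref{eq:green} therefore gives
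\[
\partial_\sigma^2g(0,e)=0\qquad\text{for an open set of }e.
\]
The matrix $\mathcal R=\nabla^2g+gI$ of radii of curvature is positive definite, and $\operatorname{tr}\mathcal R^{-1}=m$. Differentiating this identity twice at $\sigma=0$, where $\ddot{\mathcal R}=0$, we find
\[
\operatorname{tr}\big(\mathcal R^{-1}\dot{\mathcal R}\mathcal R^{-1}\dot{\mathcal R}\mathcal R^{-1}\big)=0.
\]
Hence $\dot{\mathcal R}=0$, so $\partial_\sigma g$ is locally linear in $e$. By unique continuation, $\varphi_U$ is a translation field. Therefore the nullity is at most $d$.
\end{proof}

\section{Strings in the orbit space}\label{sec:strings}

\subsection{The limit equation}
Consider one period of the unduloid with mean curvature $h(X)$ and small flux $F$. Let $b(F,X)$ be its period vector, and define its \emph{load} by
\[
Q(F,X)=\Vol\cdot\nabla h(X)-\int\langle Y(X),\nu\rangle\,\nu.
\]
We shall see that, as $\rho\to0$, chains of beads that solve \eqref{eq:main} follow solutions of
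\begin{equation}\label{eq:string0}
X'=b(F,X),\qquad F'=-Q(F,X).
\end{equation}
Let $P$ be the tangent vector of $B$ dual to the covector $w\phi^mF$. Equation \eqref{eq:virial} and its trace give
\[
(w\phi^mF)'=w\phi^m\big((\Area-h\Vol)\nabla\log w+\langle b,F\rangle\nabla\log\phi\big).
\]
The last term is the Christoffel term of the round metric. After scaling the unduloid to mean curvature $m$, the system \eqref{eq:string0} takes the intrinsic form
\begin{equation}\label{eq:string}
\gamma'=\ell(T)\frac{P}{|P|},\qquad\nabla_{\gamma'}P=E(T)\nabla w,\qquad T=\frac{|P|}{w}.
\end{equation}

We call its solutions \emph{strings}. A \emph{hair} is a string for which $P$ vanishes only at the final point, called the \emph{tip}, where $\nabla w\neq0$. Let $\sigma$ be the parameter distance to the tip. In terms of $\gamma$ and $P/\sigma$, equation \eqref{eq:string} is a Volterra equation that is $C^1$, by \eqref{eq:ellE}. Thus a hair is determined by its tip and its parameter length, and it depends on them in a $C^1$ way.

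\begin{definition}
A \emph{network} consists of strings, called \emph{stems}, that start at a common point with $\sum P=0$, and of hairs that start at their final points. At the final point of each stem, its vector $P$ is the sum of those of its hairs. The network is \emph{nondegenerate} if the linearization of these equations, with all parameter lengths fixed, has only the zero solution.
\end{definition}

\subsection{Axial hairs}
Let $v_1,\dots,v_k\in T_oB$ be the unit vectors in the directions of $\nabla r_1,\dots,\nabla r_k$, and let $V$ be their span. They are the vertices of a regular simplex in $V$. We have $T_oB=V$ or $T_oB=V\oplus\R\partial_\zeta$, and statements about $\partial_\zeta$ are to be ignored in the first case. The Hessian of $\log w$ at $o$ equals $-2k$ on $V$, and $-k$ on $\partial_\zeta$.

Call $\pm v_i$ and $\pm\partial_\zeta$ the \emph{axial directions}. By symmetry, $\nabla w$ is tangent to the geodesic from $o$ in an axial direction $e$. Hence its segment of small length $L$ is a hair, which we call \emph{axial}.

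\begin{lemma}\label{lem:hair}
For small $L$, axial hairs have the following properties.
\begin{itemize}
\item[(i)] The initial value of $|P|$ has positive derivative in $L$, and tends to $0$ with $L$. For fixed parameter length, the initial point is a local diffeomorphism of the tip.
\item[(ii)] Let $K$ be the derivative of the initial value of $P$ with respect to the initial point, for fixed parameter length. Then $K$ preserves $V$ and $\R\partial_\zeta$, and it is positive on the latter. As $L\to0$, the restriction $K|_V$ tends to $0$ if $e=\pm\partial_\zeta$, and to $\mp c\,\Pi_i$ if $e=\pm v_i$. Here $c>0$, and $\Pi_i$ is the projection onto $V\cap v_i^\perp$.
\item[(iii)] Let $J_L(r)\colon e^\perp\to e^\perp$ send the initial normal displacement of a variation through hairs to its normal displacement at distance $r$ from $o$. For almost every $(L,L')$, there is no $r$ at which both $J_L(r)$ and $J_{L'}(r)$ are singular.
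\end{itemize}
\end{lemma}

\begin{proof}
Rescale distances by $L$ and $P$ by $L^2$. By \eqref{eq:ellE}, the equations converge in the $C^1$ sense to those with $\ell=2$, $E=E(0)$ and $w$ quadratic. In the limit, a longitudinal displacement is constant along the hair, and an outward one increases $|P|$. This proves the claims about the direction $e$, on which $K$ is positive and $O(L)$.

Let $p(r)=|P|$, so that $p'=(E/\ell)w'$. The normal variations decouple along parallel unit fields $e'$ in $V\cap e^\perp$ or in $\R\partial_\zeta$. Each component is a multiple of the bounded solution of
\begin{equation}\label{eq:jacobi}
(py')'=\Big(\frac E\ell\,\nabla^2w(e',e')-p\Big)y,\qquad y(L)=1.
\end{equation}
The corresponding eigenvalue of $K$ is $p(0)y'(0)/y(0)$. In the variable $\tau=r/L$, this equation converges to Legendre's equation $((1-\tau^2)y')'+\mu y=0$. Here $\mu=1$ if $e'=\partial_\zeta$, $\mu=4$ if $e=\pm\partial_\zeta$, and $\mu=2$ otherwise.

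The Legendre function with $\mu=1$ has positive value and derivative at $0$, and the one with $\mu=4$ does not vanish at $0$. This settles the first two cases, in which the eigenvalue is $O(L)$.

For $\mu=2$, the limit is $y=\tau$, and we need the next order. Taking the Wronskian of $y$ with $\sin r$, we obtain
\[
p(0)y(0)=\int_0^L\frac E\ell\,\big(\nabla^2w(e',e')-w'\cot r\big)\,y\sin r\,\dd r.
\]
For $e=\pm v_i$, direct computation gives
\begin{align*}
\nabla^2w(e',e')/w&=-2k\mp\frac{2k}{\sqrt{k-1}}\,r+O(r^2),\\
w'\cot r/w&=-2k\pm\frac{k(k-2)}{\sqrt{k-1}}\,r+O(r^2).
\end{align*}
Since $p(0)\sim c_1L^2$, it follows that $y(0)\sim\mp c_2L$, with $c_1,c_2>0$. As $y'(0)\sim1/L$, the eigenvalue tends to $\mp c_1/c_2$. This proves (i) and (ii).

For (iii), note that $\dd(wT)/\dd w=(E/\ell)(T)$. Thus $T$ is a function of $\theta=w/w(L)$ that does not depend on $L$. With $\theta$ as independent variable, \eqref{eq:jacobi} is, near the tip, a Volterra equation that depends analytically on $L$. Hence $y(r)$ is analytic in $L>r$, for each fixed $r>0$. It tends to $1$ as $L\to r$, so it vanishes for only countably many $L$. Each $J_{L'}$ is singular at only finitely many $r$, all positive, and (iii) follows.
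\end{proof}

\subsection{An embedded network}

\begin{proposition}\label{prop:network}
There exist rigid models with arbitrarily small end fluxes $F_1,\dots,F_N$, for which there are embedded nondegenerate networks whose stems start at $o$ with these fluxes. The stems can be taken arbitrarily short, and the hairs arbitrarily close to axial hairs. At the final point of each stem, all angles exceed $70^\circ$.
\end{proposition}

\begin{proof}
First, we write a generic vector $F$ as a positive combination of axial directions that span $T_oB$. For the $\zeta$-component, use $\pm\partial_\zeta$. For the component in $V$, if $k\geq4$, use the identity $F_V=\frac{k-1}k\sum\langle F,v_i\rangle v_i$. If $k=3$, use the two vectors among the $\pm v_i$ that are $120^\circ$ apart and whose bisector is closest to $F_V$. The chosen directions make acute angles with $F$, and angles of at least $\arccos\frac13>70^\circ$ with each other.

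Take a rigid model with generic fluxes, and decompose each $w(o)F_i$ in this way. Each term is the initial vector of an axial hair. Let $\mathbf K$ be the sum of the operators $K$ of all these hairs. It is positive on $\partial_\zeta$.

Now add $k$ ends of very small flux, with generic directions near $v_1,\dots,v_k$. By Lemma~\ref{lem:hair}(ii), this changes $\mathbf K|_V$ by approximately $c(k-2)\sum\Pi_i$ if $k\geq4$, and by approximately $2c\sum\Pi_i$ if $k=3$. Both are positive multiples of the identity. Such ends can be added after first adding, for each $i$, an auxiliary end almost orthogonal to $v_i$ and to an existing end. Repeating the operation, we obtain a rigid model for which $\mathbf K$ is invertible. By rigidity, we may still perturb the $F_i$ freely, subject to $\sum F_i=0$. Since $N\geq3$, any two of them vary independently.

Choose $\lambda_i>0$, and set $x_i=\lambda_iF_i$. For small $\varepsilon$, follow the string that starts at $o$ with flux $F_i$ up to the point $\varepsilon x_i+o(\varepsilon)$. By Lemma~\ref{lem:hair}(i), there are hairs from this point, close to the chosen axial ones, whose initial values of $|P|$ can be prescribed. Their directions span the tangent space, so these values can be chosen to balance the stem. This gives a network. As $\varepsilon\to0$, its linearized equations reduce to $\mathbf K\xi=0$, where $\xi$ is the displacement of the common initial point. Hence it is nondegenerate for small $\varepsilon$.

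After dilation by $1/\varepsilon$, the network converges to a union of segments $[0,x_i]$ and rays $x_i+\R_+e$. Since $d\geq3$, this is an embedded tree for generic $(F_i,\lambda_i)$. At larger scales, hairs with different axial directions diverge.

Two hairs with the same axial direction belong to different stems $i$ and $j$. At distance $r$ along the axis, their normal coordinates differ by
\[
\varepsilon\big(J_L(r)x_i^\perp-J_{L'}(r)x_j^\perp\big)+o(\varepsilon),
\]
uniformly in $r$. Fix a generic pair $(L,L')$. Because of the factors $\lambda_i$ and $\lambda_j$, the pair $(x_i,x_j)$ still ranges over an open set. By Lemma~\ref{lem:hair}(iii), vanishing of the leading term at a given $r$ is a linear condition of codimension $d-1\geq2$ on this pair. Thus, generically, it vanishes for no $r$, and the network is embedded for small $\varepsilon$.
\end{proof}

\section{Main existence result}\label{sec:main}

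\begin{theorem}\label{thm:main}
Fix a model and a network as in Proposition~\ref{prop:network}, with sufficiently small fluxes and sufficiently short stems. For every sufficiently small $\rho>0$, equation \eqref{eq:main} has an embedded solution $\Sigma_\rho$ diffeomorphic to $T^m$. As $\rho\to0$, the sets $\rho\Sigma_\rho$ converge to the network.
\end{theorem}

\begin{proof}
Cut each end of the model beyond all branching beads, and call the remaining finite set of beads the \emph{trunk}. Continue each end by the corresponding stem and hairs. An edge of parameter length $s_e$ is represented by a chain of $\lfloor s_e/\rho\rfloor$ beads, and its parameter interval is divided into equal subintervals, one for each bead. On a stem, keep the reference direction of the end it replaces. On a hair, use its axial direction. This gives finite trees to which Lemma~\ref{lem:tree} applies.

Let $\mathcal B$ be the Banach space whose elements $\mathbf F$ consist of:
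\begin{itemize}
\item a point $X_0\in\R^d$;
\item a vector $F_v$ for each bead of the trunk;
\item a continuous function $F$ on each edge of the network.
\end{itemize}
On a hair, we require $F/\sigma$ to be continuous, and use its supremum as the norm. The model and the network define a point $\mathbf F^0$, with $X_0=0$. Let $\mathcal U$ be a small closed ball around it. For $\mathbf F\in\mathcal U$ and a bead $v$ on an edge, let $F_v$ be the value of $F$ at the beginning of its subinterval. These vectors are small, nonzero and close in direction to the reference directions.

\smallskip\noindent\emph{Step 1: solving up to forces.}
Place the origin of the model at $X_0/\rho$. Given points $X_v$, use the functions
\[
f_v(x,\nu)=h(X_v+\rho x)-\rho\langle Y(X_v+\rho x),\nu\rangle,
\]
and use the constant $h(X_v)$ for the fluxes to the children of $v$. The index $v=0$ stands for the core. The functions $f_v$ all represent the right side of \eqref{eq:main}, provided that
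\begin{equation}\label{eq:labels}
X_v=X_{\mathrm{parent}}+\rho\,b_v.
\end{equation}
Fix the core variables $(u,t_s,q_s)$, and sum \eqref{eq:labels} from the root. By Lemma~\ref{lem:tree}, this gives a fixed point problem for the $X_v$, whose Lipschitz constant is at most $C(n)$ times the parameter length of a branch of the network, plus $O(\rho)$. As the fluxes are small and the stems are short, it is a contraction of a small ball. Thus \eqref{eq:labels} has a unique solution, whose derivative in the core variables is $O(\rho)$.

On the core, we impose $H=f_0+\langle a_0,\nu\rangle$, the matching condition (b), and that the necks at the sites have the fluxes prescribed by $\mathbf F$. For the model, the linearization of these equations in $(u,t_s,q_s)$ has index zero and kernel $\ker\dd\Phi$, of dimension $d$. By \eqref{eq:flux}, the terms $\langle a_0,\nu\rangle$ span a complement of its image. Hence the linearization in $(u,t_s,q_s,a_0)$ is invertible, once we restrict to a complement of the kernel.

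At any fixed distance from the core, our data are as close as we wish to those of the model, if $\mathcal U$ and $\rho$ are small. By the last assertion of Lemma~\ref{lem:tree}, our equations on the core are then $C^1$-close to those of the model. So they have a solution that depends continuously on $\mathbf F\in\mathcal U$. We obtain a closed hypersurface that solves \eqref{eq:main} up to the terms $\langle a_v,\nu\rangle$.

\smallskip\noindent\emph{Step 2: balancing equations.}
Let $\Sigma_v$ be the part of this hypersurface between the waists adjacent to $v$. Let $D_v$ span the waist between $v$ and its parent. Define $Q_v$ by
\[
\rho\,Q_v=\int_{\Sigma_v}\big(f_v-h(X_v)\big)\nu+\big(h(X_v)-h(X_{\mathrm{parent}})\big)\int_{D_v}\vec n.
\]
For the core, omit the last term and set $F_0=0$. The $Q_v$ are uniformly bounded. By \eqref{eq:flux},
\[
F_v-\sum_{\text{children}}F_{v'}=\rho\,Q_v+\int\langle a_v,\nu\rangle\,\nu,
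\]
where the integral is over $\Sigma_v$ minus its necks. Therefore, all $a_v$ vanish if and only if each $F_v$, including $F_0$, is the sum of $\rho Q_{v'}$ over $v$ and all its descendants.

Define $\Psi_\rho\colon\mathcal U\to\mathcal B$ as follows. Spread each $\rho Q_v$ uniformly over the subinterval of $v$. Replace $F(s)$ by the total load beyond $s$. On the trunk, replace $F_v$ by the sum just described. Replace $X_0$ by $X_0+\rho\sum_vQ_v$, where the sum includes the core. This map is continuous and has finite-dimensional range, and its fixed points give solutions of \eqref{eq:main}.

Define $\Psi_0$ in the same way, with load density $Q(F,X)$ on the edges and no load on the core and trunk, where $X'=b(F,X)$ and $X$ starts at $X_0$. Its fixed points are networks. By \eqref{eq:ellE}, $\Psi_0$ is $C^1$. It is compact, because on a hair the new $F/\sigma$ is an average of $Q(F,X)$, which tends to its value at the tip uniformly on $\mathcal U$. By nondegeneracy, for small $\mathcal U$ the only fixed point of $\Psi_0$ is $\mathbf F^0$, and its Leray--Schauder index is $\pm1$.

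\smallskip\noindent\emph{Step 3: passing to the limit.}
Suppose that $\rho_i\to0$, $\tau_i\in[0,1]$, and that $\mathbf F_i\in\mathcal U$ satisfy
\[
\mathbf F_i=(1-\tau_i)\Psi_0(\mathbf F_i)+\tau_i\Psi_{\rho_i}(\mathbf F_i).
\]
We claim that $\mathbf F_i\to\mathbf F^0$ in $\mathcal B$.

The functions $F$ and the polygons through the $X_v$ are uniformly Lipschitz, so a subsequence converges uniformly to some $(F,X)$. Consider beads whose parameters tend to an interior point of an edge. At any fixed number of steps from them, the data converge to the constant data of a doubly infinite chain. By Lemma~\ref{lem:tree}, the hypersurfaces converge there to the unduloid with mean curvature $h(X)$ and flux $F$. Thus $b_v\to b(F,X)$, and
\[
Q_v\to\int\big(\langle\nabla h,x\rangle-\langle Y,\nu\rangle\big)\nu+\langle\nabla h,b\rangle\int_D\vec n=Q(F,X),
\]
where the last equality is the Divergence Theorem on one period.

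Near a tip, the necks are small. So, as $\sigma\to0$ and $i\to\infty$, the beads converge to a round sphere, and $Q_v$ converges to the value of $Q$ at the tip. Hence $F/\sigma$ also converges uniformly. By dominated convergence, the limit is a fixed point of $\Psi_0$, which proves the claim.

In particular, for small $\rho$ the linear homotopy from $\Psi_0$ to $\Psi_\rho$ has no fixed point on $\partial\mathcal U$. Thus $\Psi_\rho$ has a fixed point, which tends to $\mathbf F^0$ as $\rho\to0$. It gives a closed solution $\Sigma_\rho$ of \eqref{eq:main}, which is smooth by elliptic regularity.

\smallskip\noindent\emph{Step 4: topology and embeddedness.}
The hypersurface $\Sigma_\rho$ is obtained from the core by connected sums with round spheres along finitely many finite trees. Hence it is diffeomorphic to $T^m$.

At bounded distance from the core, it converges to the model, which is embedded. Farther out, while $|X-X_0|$ is small, the chains follow the pairwise distinct directions $F_i$, so they are disjoint. Each chain is almost straight, hence embedded. Near the final point of a stem, the chains diverge at angles greater than $65^\circ$, so they meet only at their common bead. Everywhere else, different chains converge after scaling by $\rho$ to disjoint arcs of the network. Thus $\Sigma_\rho$ is embedded for small $\rho$.
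\end{proof}

\begin{proof}[Proof of the Theorem in the Introduction]
The cases $n\leq4$ were treated in Subsection~\ref{subsec:reduction}. For $n\geq5$, apply Theorem~\ref{thm:main} with $\rho=m/\HH$. The preimage of $\rho\Sigma_\rho\subset B$ is an embedded hypersurface of $S^{n+1}$ with constant mean curvature $\HH$, diffeomorphic to $T^m\times\T^k=T^n$.

If $n=2l$, this hypersurface is invariant under the diagonal circle of $\T^{l+1}$. The Hopf fibration $S^{2l+1}\to\C P^l$ is a Riemannian submersion with geodesic fibers. Therefore, the quotient is an embedded $T^{2l-1}$ in $\C P^l$ with the same constant mean curvature.
\end{proof}

\end{document}
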